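\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\title{Birational rigidity of conic bundles\\ with discriminant of degree at least nine}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\OO}{{\cal O}}
\newcommand{\EE}{{\cal E}}
\newcommand{\QQ}{{\cal Q}}
\newcommand{\mm}{{\mathfrak m}}
\newcommand{\Cl}{\mathop{\rm Cl}\nolimits}
\newcommand{\Bir}{\mathop{\rm Bir}\nolimits}
\newcommand{\Aut}{\mathop{\rm Aut}\nolimits}
\newcommand{\eps}{\varepsilon}
\newcommand{\proof}{\noindent{\bf Proof.} }
\newcommand{\qed}{\hfill$\Box$\medskip}

\begin{document}

\maketitle

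\paragraph{Abstract.} We prove that every standard conic bundle over
$\PP^2$ whose discriminant curve has degree $d\ge 9$ is birationally rigid.
Sarkisov's theorem gives this for $d\ge 12$. For $d\ge 10$ every birational
map to a Mori fiber space is fiberwise. The same holds for $d=9$ outside
one explicit family, whose general member has a non-fiberwise involution,
and it fails for $d=8$. We also obtain a rigidity criterion over an
arbitrary rational base. The proof bounds the anticanonical volume that
inverse flips can create, and so produces an anticanonical pencil.

\section{Description of a conic bundle}

We work over $\mathbb C$. Mori fiber spaces are projective,
$\mathbb Q$-factorial and terminal. A {\it conic bundle} is a
three-dimensional Mori fiber space $\pi:X\to S$ over a rational surface. It
is {\it standard} if $X$ and $S$ are smooth.

We recall some facts from \cite{Sa2,Pr}. The surface $S$ is
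$\mathbb Q$-factorial and has rational singularities. All fibers of $\pi$
are curves. Outside finitely many of them, $X$ is smooth and the fibers are
plane conics. The degenerate conics lie over a reduced curve
$\Delta\subset S$, the discriminant, and their components define a
nontrivial double cover of each component of $\Delta$. We have
\begin{equation}
\label{Ksq}
   \pi_*K_X^2\equiv-(4K_S+\Delta).
\end{equation}
For a standard conic bundle $\Delta$ is nodal, and at each node the cover is
branched on both branches.

\paragraph{Other models of the base.}
The generic fiber $X_\eta$ defines a class in the Brauer group of
${\mathbb C}(S)$. For a normal projective model $S'$ of this field, let
$\Delta_{S'}$ be the union of the curves along which the class is ramified.
Thus $\Delta_S=\Delta$, and the residues are the double covers above. If
$S'$ is smooth, the reciprocity law of \cite{AM} says that at every point the
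cover is branched on an even number of branches of $\Delta_{S'}$. A
nontrivial double cover of $\PP^1$ has at least two branch points, so we get:
\begin{itemize}
\item[{\bf(R)}] a smooth rational component of $\Delta_{S'}$ meets the rest
of $\Delta_{S'}$ in at least two points.
\end{itemize}

\begin{definition}
We denote by $\gamma(X)$ the minimum of $\Delta_{S'}\cdot\ell$, taken over
all smooth projective models $S'$ of $S$ and all fibrations $S'\to\PP^1$ with
general fiber $\ell\simeq\PP^1$.
\end{definition}

\begin{lemma}
\label{plane}
Let $X\to\PP^2$ be a standard conic bundle with $d=\deg\Delta\ge9$. Then
$\gamma(X)\ge8$. If a second plane model $S'$ of the base is obtained by a
Cremona map of degree $n$, then $\deg\Delta_{S'}\ge n(d-3)+3$.
\end{lemma}
\proof
Blow up a point of the base. By reciprocity, the exceptional curve is
ramified exactly when the point is a node of $\Delta$. The new ramification
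curve is again nodal, with covers branched at the nodes. By induction,
$$
   K_{S'}+\Delta_{S'}\ge\sigma^*(K_{\PP^2}+\Delta)
$$
for every sequence of blow-ups $\sigma:S'\to\PP^2$. Hence
$(K_{S'}+\Delta_{S'})\cdot\ell\ge n(d-3)$ for a nef curve $\ell$ whose image
has degree $n$. Apply this to a general fiber, for which
$K_{S'}\cdot\ell=-2$, and to the preimage of a general line of the second
plane, for which $K_{S'}\cdot\ell=-3$.
\qed

\paragraph{Conic bundles over the plane.}
Let $\pi:Y\to\PP^2$ be any conic bundle, with discriminant of degree $d>0$.
Throughout the paper $H=-K_Y$, and $L$ is the pullback of the class of a
line. The generic fiber has no rational point, so
$$
   \Cl(Y)={\mathbb Z}H\oplus{\mathbb Z}L,\qquad
   H\cdot L^2=2,\qquad H^2\cdot L=12-d.
$$
The sheaf $\EE=\pi_*\OO_Y(H)$ is reflexive of rank 3, hence locally free.
Let $\PP(\EE)$ be the bundle of its one-dimensional quotients. We also write
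$H$ for the tautological class. Outside finitely many fibers, $Y$ is the
zero locus in $\PP(\EE)$ of a quadratic form $q$, and $\Delta=\{\det q=0\}$.
By adjunction,
\begin{equation}
\label{form}
   c_1(\EE)=9-d,\qquad q\in H^0\bigl(\PP^2,(S^2\EE)(d-6)\bigr).
\end{equation}

\begin{proposition}
\label{model}
Suppose $\gamma(Y)\ge8$. Then $d\ge9$. If $d\le10$, or if $\Delta$ has no
point of multiplicity greater than $2$, then $Y$ is isomorphic to the divisor
$\{q=0\}\subset\PP(\EE)$. If $d=9$, then $Y$ is smooth.
\end{proposition}
\proof
Let $p$ be a point of multiplicity $m$ on $\Delta$, and let $E$ be the
exceptional curve of its blow-up. Put $\epsilon_p=1$ if $E$ is ramified and
$\epsilon_p=0$ otherwise. The pencil of lines through $p$ gives
\begin{equation}
\label{mult}
   d-m+\epsilon_p\ge8.
\end{equation}
At a smooth point of $\Delta$ we have $\epsilon_p=0$ by {\bf(R)}, so $d\ge9$.

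Suppose $q(p)=0$. Then $m\ge3$. If $m=3$, then $q$ divided by a local
equation of $E$ is nondegenerate at the generic point of $E$, so
$\epsilon_p=0$. In all cases $m-\epsilon_p\ge3$, and (\ref{mult}) gives
$d\ge11$. Thus $q$ vanishes nowhere under our assumptions. The divisor
$\{q=0\}$ then has one-dimensional fibers, is normal, and is isomorphic to
$Y$ in codimension 1. The anticanonical classes of both varieties are ample
over $\PP^2$, so the varieties are isomorphic.

Let $d=9$. The threefold $Y$ is smooth outside the fibers over the singular
points of $\Delta$. At such a point $p$ we have $m=2$ and $\epsilon_p=1$. If
$q(p)$ had rank 2, the conic would have a point over the completed local
ring at $p$, and $E$ would be unramified. So $q(p)$ has rank 1. In local
coordinates $u,v$ we can write
$$
   q=x^2+u\,q_1(y,z)+v\,q_2(y,z)+(\mbox{terms of higher order in }u,v).
$$
The residue along $E$ is the class of the discriminant of the binary form
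$uq_1+vq_2$. Since it is not a square, $q_1$ and $q_2$ have no common zero.
This says that $Y$ is smooth along the fiber over $p$.
\qed

\section{Description of birational automorphisms}
\label{autos}

\paragraph{An involution in degree 9.}
Put $\QQ=T_{\PP^2}(-1)$.

\begin{definition}
A standard conic bundle $Y\to\PP^2$ is called special if
$\EE\simeq\QQ\oplus\OO(-1)$.
\end{definition}
By (\ref{form}), a special conic bundle has $d=9$. On
$\PP(\QQ\oplus\OO(-1))$ the class $2H+3L$ is ample and free. By the theorems
of Bertini and Lefschetz, its general member is a special conic bundle.

Let $Y$ be special. The common zero locus of the three sections of $\QQ$ is
the plane $\Pi=\PP(\OO(-1))\subset\PP(\EE)$. The restriction of $q$ to $\Pi$
is a linear form, which is nonzero because $\pi$ has no section. So the base
scheme of $|H|$ on $Y$ is a line $\Gamma\subset\Pi$. Let $\tilde Y\to Y$ be
its blow-up, with exceptional divisor $E$. The class $-K_{\tilde Y}=H-E$
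defines a morphism
$$
   \varphi:\tilde Y\to\check\PP^2
$$
to the dual plane. Its fiber over a line $\ell\subset\PP^2$ is the curve
\begin{equation}
\label{fiber}
   a_1x^2+a_2xy+a_3y^2=0
\end{equation}
on $\PP(\OO_\ell(-1)\oplus\OO_\ell)$, where $a_i$ is a form of degree $i$ on
$\ell$. This equation is not identically zero, since $\pi^{-1}(\ell)$ is a
prime divisor. The general fiber has genus one. For $\ell\ne\pi(\Gamma)$,
the divisor $E$ meets the fiber in the single reduced point $y=a_1=0$.

Take $E$ as the origin on the generic fiber of $\varphi$, and let $\tau$ be
the inversion. As $K_{\tilde Y}$ is trivial over $\check\PP^2$, the map
$\tau$ is an isomorphism in codimension 1 (\cite{KM}, theorem 3.52). It
preserves $E$. Hence it induces a birational involution of $Y$ that is an
isomorphism in codimension 1, and we keep the name $\tau$ for it. This
involution preserves the fibration $\pi$ if and only if $\tau^*L=L$ in
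$\Cl(Y)$.

\begin{proposition}
\label{tau}
(i) If $\tau^*L=L$, then $H-\eps L$ is not movable for any $\eps>0$.

\noindent (ii) For a general special conic bundle, $\tau^*L\ne L$.
\end{proposition}
\proof
{\it(i)} On the generic fiber of $\varphi$ the class $L$ has degree 2, so
$L+\tau^*L\sim4E$ there. If $\tau^*L=L$ on $Y$, the same holds on
$\tilde Y$, as we see by comparing degrees on this fiber. Then $2L-4E$ is
equivalent to a divisor that is vertical for $\varphi$. It is not
proportional to $H-E$. Since $\varphi$ has one-dimensional fibers, the
preimage of some irreducible curve in $\check\PP^2$ must be reducible.

Only one component of this preimage meets $E$ over the general point of the
curve. Any other component is swept out by curves $C$ with
$E\cdot C=H\cdot C=0$, and hence $L\cdot C>0$. These curves cover a divisor
on $Y$ and are negative against $H-\eps L$.

{\it(ii)} By the proof of (i), it is enough to see that $\varphi$ has only
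finitely many reducible fibers. In the 9-dimensional space of equations
(\ref{fiber}), those that factor form a set of dimension 7. For each line
$\ell$ the map $q\mapsto(a_1,a_2,a_3)$ is surjective, because
$H^1((S^2\EE)(2))=0$ and $\OO_\ell(-1)\oplus\OO_\ell$ is a direct summand of
$\EE|_\ell$. The lines form a two-dimensional family, and the claim follows.
\qed

\paragraph{An involution in degree 8.}
Let $\EE=\QQ\oplus\OO$, and let $Y\in|2H+2L|$ be general. This is a standard
conic bundle with $d=8$. The general fiber of the morphism
$\PP(\EE)\to\PP^3$ given by $|H|$ projects isomorphically onto a general line
of $\PP^2$, and it meets $Y$ in two points. Exchanging these points gives a
birational involution of $Y$. It does not preserve $\pi$: otherwise it would
induce a nontrivial birational map of $\PP^2$ preserving a general line.

\section{Formulation of the main result}

A birational map between Mori fiber spaces is {\it square} if it covers a
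birational map of the bases and induces an isomorphism of the generic fibers.

\begin{definition}
A conic bundle $X\to S$ is birationally rigid if every Mori fiber space
birational to $X$ admits a square birational map to $X\to S$. It is
birationally superrigid if every birational map from $X$ to a Mori fiber
space is square.
\end{definition}

\begin{theorem}
\label{main}
Let $X\to\PP^2$ be a standard conic bundle with discriminant of degree
$d\ge9$. Then $X$ is birationally rigid. It is birationally superrigid if
$d\ge10$, and also if $d=9$ and $X$ is not square birational to a special
conic bundle.
\end{theorem}

No generality assumption is made. By section \ref{autos}, superrigidity fails
for a general special conic bundle, and it fails for some conic bundles with
$d=8$. Theorem \ref{main} is a case of the following criterion.

\begin{theorem}
\label{general}
Let $X\to S$ be a conic bundle with $\gamma(X)\ge8$. Suppose $X$ is not
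square birational to a conic bundle over $\PP^2$ whose discriminant has
degree $11$ and a point of multiplicity at least $3$. Then $X$ is
birationally rigid. It is birationally superrigid unless it is square
birational to a special conic bundle.
\end{theorem}

We do not know whether the assumption on curves of degree 11 can be removed.

\begin{corollary}
\label{cor}
Let $X\to\PP^2$ be a standard conic bundle with $d\ge9$.

\noindent (i) $X$ is not birational to any Mori fiber space over a point or
a curve.

\noindent (ii) A standard conic bundle $X'\to\PP^2$ is birational to $X$ if
and only if the two discriminant curves, together with their double covers,
are projectively equivalent.

\noindent (iii) Suppose $d\ge10$, or $d=9$ and $\Delta$ is a general curve of
this degree. Then there is an exact sequence
$$
   1\longrightarrow\Aut(X_\eta)\longrightarrow\Bir(X)
    \longrightarrow G\longrightarrow1,
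$$
where $G$ is the finite group of projective transformations preserving
$\Delta$ and its double cover.
\end{corollary}

\paragraph{Earlier work.}
Sarkisov \cite{Sa1,Sa2} proved that a standard conic bundle with
$|4K_S+\Delta|\ne\emptyset$ is superrigid. Over the plane this means
$d\ge12$. By (\ref{Ksq}), his condition is the counterpart of Pukhlikov's
$K^2$-condition for del Pezzo fibrations \cite{Pu}. Grinenko's work on the
double cone \cite{Gr1} handles del Pezzo fibrations that violate the
$K^2$-condition, and he later proposed that rigidity is governed by the
position of $-K$ in the movable cone \cite{Gr2}. For conic bundles,
conjectures going beyond Sarkisov's bound are due to Corti \cite{Co2} and to
Brown, Corti and Zucconi (\cite{BCZ}, \S3.5), the expected bound over the
plane being $d\ge9$. The latter paper also contains non-rigid examples with
$d=7$. Shokurov's conjecture on the irrationality of conic bundles is treated
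in \cite{CKPZ} by quantum cohomology, which we do not use.

The reduction in section \ref{links} follows the way the Sarkisov program is
applied to conic bundles in \cite{Is,Pr}. Formula (\ref{volume}) is an
elementary case of the formula for the derivative of the volume \cite{BFJ}.
The new ingredients are the estimate of section \ref{sections} and the study
of pencils in section \ref{pencils}.

\section{Non-square links}
\label{links}

We use the Sarkisov program in the following form (\cite{Co1}; \cite{Co2},
\S2). Every birational map between three-dimensional Mori fiber spaces is a
composition of elementary links. Links of types I and II that start from a
conic bundle $Y\to S$ are square, and so are the other links in which the
base changes birationally.

In each remaining link there is a contraction $S\to R$ with $\rho(S/R)=1$ and
$\dim R\le1$, and the link is the two-ray game on $Y$ over $R$. It consists
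of inverse flips, flops and flips
\begin{equation}
\label{game}
   Y=Y_0\dashrightarrow Y_1\dashrightarrow\ldots\dashrightarrow Y_r
\end{equation}
between $\mathbb Q$-factorial terminal varieties, followed by a $K$-negative
extremal contraction that is divisorial or of fiber type. The nef cones of
the $Y_i$ over $R$ cover the two-dimensional movable cone of $Y$ over $R$.
The contractions at both ends are $K$-negative, so $-K_Y$ lies in the
interior of this cone.

\begin{proposition}
\label{reduction}
Suppose a non-square link starts from a conic bundle $Y\to S$ with
$\gamma(Y)\ge8$. Then $R$ is a point, $S\simeq\PP^2$, and $9\le d\le11$.
\end{proposition}
\proof
Suppose $R$ is a curve, and let $\ell$ be a general fiber of $S\to R$. The
surface $\pi^{-1}(\ell)$ is smooth, and its anticanonical class is nef and
big. So $\ell\simeq\PP^1$, and the square of this class, which equals
$8-\Delta\cdot\ell$, is positive. This contradicts $\gamma(Y)\ge8$.

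Thus $R$ is a point and $\rho(S)=1$. Write $-K_Y\equiv M+\pi^*A$, with $M$
movable and $A$ an ample $\mathbb Q$-divisor. Then $K_Y^2\cdot\pi^*A>0$, so
$-(4K_S+\Delta)$ is ample by (\ref{Ksq}).

Let $\sigma:S'\to S$ be the minimal resolution. An exceptional curve $E$ is
smooth and rational, with $E^2=-b\le-2$. By {\bf(R)} we have
$\Delta_{S'}\cdot E\ge2-b$, so
$$
   (4K_{S'}+\Delta_{S'})\cdot E\ge3(b-2)\ge0.
$$
The negativity lemma gives $4K_{S'}+\Delta_{S'}\le\sigma^*(4K_S+\Delta)$. If
$S'$ is not $\PP^2$, it has a fibration with general fiber
$\ell\simeq\PP^1$, and we obtain $\Delta_{S'}\cdot\ell<8$. This is
impossible. So $S\simeq\PP^2$ and $d\le11$, while $d\ge9$ by proposition
\ref{model}.
\qed

In the next two sections we consider a conic bundle $Y\to\PP^2$ that
satisfies the following condition:
\begin{itemize}
\item[{\bf(L)}] $Y=\{q=0\}\subset\PP(\EE)$ and $9\le d\le11$; the threefold
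$Y$ is smooth if $d=9$; and a non-square link (\ref{game}) starts from $Y$.
\end{itemize}
In particular, $H$ is big and $H-\eps L$ is movable for some $\eps>0$. Our
aim is to show that such a conic bundle is special.

\section{Anticanonical sections}
\label{sections}

The number $H^3$ may be negative, and the model $Y_i$ on which $H$ is nef may
have singular points of high index. So the Riemann--Roch theorem alone does
not give sections of $H$. We shall see that the inverse flips in (\ref{game})
cannot add much volume without also adding sections.

\begin{lemma}
\label{big}
Assume {\bf(L)}. If $D\sim H-kL$ is a prime divisor with $k\ge0$, then $H|_D$
is big. Moreover, either $k=0$, or $k=1$ and $d=9$.
\end{lemma}
\proof
The movable class $H-\eps L$ restricts to a pseudoeffective class on $D$. The
class $L|_D$ is nef and big, because $D\to\PP^2$ has degree 2. So $H|_D$ is
big, and $0<H\cdot L\cdot D=12-d-2k$.
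\qed

\begin{proposition}
\label{nonvanishing}
Assume {\bf(L)}. Then $h^0(Y,H)\ge2$. If $|H-L|$ is not empty, then
$h^0(Y,H)\ge4$.
\end{proposition}

The proof takes the rest of this section. Fix a general line
$\ell\subset\PP^2$ and put $\Sigma=\pi^{-1}(\ell)$. This surface is smooth.
Since $H$ is movable, $H|_\Sigma$ is nef.

\begin{lemma}
\label{surface}
We have $H^1(\Sigma,H+kL)=0$ for $k\ge1$, and $(H+kL)|_\Sigma$ is free for
$k\ge2$. If $d=9$, then $(H+kL)|_\Sigma$ is very ample for $k\ge1$.
\end{lemma}
\proof
Write $\EE|_\ell=\OO(a_1)\oplus\OO(a_2)\oplus\OO(a_3)$, with
$a_1\le a_2\le a_3$. The quotient $\OO(a_1)$ defines a section
$s\subset\PP(\EE|_\ell)$ with $H\cdot s=a_1$. If $a_1<0$, then
$s\not\subset\Sigma$, and so
$$
   0\le\Sigma\cdot s=2a_1+d-6.
$$
Thus $a_1\ge-2$, which proves the first two statements.

Let $d=9$. Then $a_1\ge-1$. Also $0\le H\cdot(H-a_3L)\cdot L=3-2a_3$, because
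$H-a_3L$ is effective on $\Sigma$. As $a_1+a_2+a_3=0$, the splitting type is
$(0,0,0)$ or $(-1,0,1)$. Only the second type with $k=1$ needs an argument.
In this case $|H+L|$ contracts $s$ to a point and embeds its complement in
$\PP(\EE|_\ell)$. The surface $\Sigma$ meets $s$ in one reduced point, so it
is embedded.
\qed

\paragraph{Counting sections.}
For $k\ge1$, let $\delta_k$ be the codimension of the image of the
restriction map
$$
   H^0(Y,H+kL)\longrightarrow H^0(\Sigma,H+kL).
$$
By lemma \ref{surface},
$$
   h^0(H+kL)-h^0(H+(k-1)L)=\chi(H+kL)-\chi(H+(k-1)L)-\delta_k.
$$
For large $k$ we have $h^0(H+kL)=\chi(H+kL)$. In terms of the Chern classes
of $\EE$,
$$
   \chi(H)=3+\tfrac12(c_1^2+3c_1)-c_2,\qquad H^3=c_1^2+3c_1-2c_2.
$$
Summing over $k$, we obtain
\begin{equation}
\label{count}
   h^0(Y,H)=\tfrac12H^3+3+\sum_{k\ge1}\delta_k.
\end{equation}

\paragraph{Computing the volume.}
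Let $f:U\to Y$ and $f_i:U\to Y_i$ be a common resolution of the varieties in
(\ref{game}). For real $t\ge0$, choose $i$ such that the transform of $H+tL$
on $Y_i$ is nef. Let $P_t$ be its pullback to $U$, and write
$$
   f^*(H+tL)=P_t+N_t.
$$
By the negativity lemma, $N_t$ is effective, and it is the smallest
$f$-exceptional divisor $N$ for which $f^*(H+tL)-N$ is nef. Hence $N_t$ is a
convex and non-increasing function of $t$, and it vanishes for large $t$. For
an integer $k\ge0$, the pullback of every member of $|H+kL|$ contains $N_k$.
Finally, let $Y_i$ be a model on which $H$ is nef. Since $Y_i$ is terminal,
\begin{equation}
\label{terminal}
   N_0=K_{U/Y}-K_{U/Y_i}\le K_{U/Y}.
\end{equation}

We take $\ell$ general with respect to $U$. Then $\Sigma'=f^*\Sigma$ is a
smooth surface, birational to $\Sigma$. The divisors $N'_t=N_t|_{\Sigma'}$
are exceptional over $\Sigma$, and $-N'_t$ is nef over $\Sigma$. Put
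$$
   e(t)=-(N'_t)^2,\qquad e(t,t')=-N'_t\cdot N'_{t'},\qquad e_0=e(0).
$$
Then $P_t^2\cdot f^*L=(H+tL)^2\cdot L-e(t)$. As $P_0$ is nef and big,
\begin{equation}
\label{budget}
   e_0<12-d.
\end{equation}

On each interval where $i$ is fixed, the derivative of $P_t$ differs from
$f^*L$ by an $f_i$-exceptional divisor. So the derivative of $P_t^3$ is
$3P_t^2\cdot f^*L$. Integrating from large $t$ down to zero gives
\begin{equation}
\label{volume}
   P_0^3=H^3+3\int_0^\infty e(t)\,dt.
\end{equation}
Together with (\ref{count}), this yields
\begin{equation}
\label{key}
   h^0(Y,H)=\tfrac12P_0^3+3-\Phi,\qquad\mbox{where}\quad
   \Phi=\frac32\int_0^\infty e(t)\,dt-\sum_{k\ge1}\delta_k.
\end{equation}

\begin{lemma}
\label{Phi}
$\Phi<2$.
\end{lemma}
\proof
Let $A\le B$ be divisors on $\Sigma'$ that are exceptional over $\Sigma$, and
suppose $-A$ and $-B$ are nef over $\Sigma$. Then
$-A^2\le-A\cdot B\le-B^2$. We apply this to the inequality
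$$
   N'_{(1-s)t+st'}\le(1-s)N'_t+sN'_{t'},\qquad 0\le s\le1,
$$
and integrate over $s$. For $t\le t'$ the result is
\begin{equation}
\label{convex}
   3\int_t^{t'}e\le(t'-t)\bigl(e(t)+e(t,t')+e(t')\bigr).
\end{equation}
Suppose $\delta_b=0$ and $(H+bL)|_\Sigma$ is free. Then $|H+bL|$ has no base
points on $\Sigma$, so $N'_t=0$ for $t\ge b$. In this case (\ref{convex})
gives
\begin{equation}
\label{first}
   3\int_0^\infty e\le b\,e_0.
\end{equation}

Assume $d\ge10$, so that $e_0<2$. Let $b$ be the least integer $k\ge2$ with
$\delta_k=0$. Then $\sum\delta_k\ge b-2$, and
$$
   \Phi\le\tfrac12b\,e_0-(b-2)<2.
$$

Now assume $d=9$, so that $e_0<3$. Let $a$ be the least $k\ge1$ with
$\delta_k\le1$, and let $b\ge a$ be the least $k\ge1$ with $\delta_k=0$. Then
\begin{equation}
\label{sum}
   \sum_{k\ge1}\delta_k\ge2(a-1)+(b-a)=a+b-2.
\end{equation}
The restriction of $|H+aL|$ to $\Sigma$ has codimension at most one in a very
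ample system. Its base scheme is therefore contained in one reduced point
$p\in\Sigma$. Blowing up $\Sigma'$ if necessary, we may assume that it
dominates the blow-up of $p$. Let $E_p$ be the total transform of the
exceptional curve of that blow-up. Then $N'_a\le E_p$, whence
$$
   e(a)\le-E_p^2=1,\qquad e(0,a)\le-N'_0\cdot E_p\le1.
$$
For the last inequality, note that $-N'_0\cdot E_p$ is the coefficient in
$N'_0$ of the first exceptional curve over $p$, and that
$N'_0\le K_{\Sigma'/\Sigma}$ by (\ref{terminal}) and adjunction.

Applying (\ref{convex}) to the intervals $[0,a]$ and $[a,b]$, we get a second
estimate:
\begin{equation}
\label{second}
   3\int_0^\infty e\le a(e_0+2)+(b-a).
\end{equation}
The sum of (\ref{first}) and (\ref{second}) reads
$$
   6\int_0^\infty e\le(a+b)(e_0+1)<4(a+b).
$$
By (\ref{sum}), $\Phi<(a+b)-(a+b-2)=2$.
\qed

Since $P_0^3>0$, formula (\ref{key}) and lemma \ref{Phi} give $h^0(Y,H)>1$.

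Suppose now that $D\in|H-L|$. A member of $|H-kL|$ with $k$ maximal is prime,
so $d=9$ by lemma \ref{big}. The system $|H|$ contains $D+|L|$, and therefore
$N_0\le f^*D$. In other words, $P_0-f^*L$ is equivalent to an effective
divisor. As $P_0$ and $f^*L$ are nef,
$$
   P_0^3\ge P_0^2\cdot f^*L\ge P_0\cdot(f^*L)^2=2.
$$
The middle term equals $3-e_0$, so $e_0\le1$. With $b$ as in the case $d=9$
above, (\ref{first}) gives $\Phi\le\frac12b-(b-1)\le\frac12$. Then
(\ref{key}) gives $h^0(Y,H)\ge\frac72$. This completes the proof of
proposition \ref{nonvanishing}.
\qed

\section{Anticanonical pencils}
\label{pencils}

\begin{proposition}
\label{special}
A conic bundle that satisfies {\bf(L)} is special.
\end{proposition}

If $Y$ is not special, we shall contradict lemma \ref{big} by means of the
following observation.

\begin{lemma}
\label{notbig}
Let $Z$ be an effective Cartier divisor on an integral projective surface. If
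$Z\cdot C\le0$ for every component $C$ of $Z$, then $Z$ is not big.
\end{lemma}
\proof
We may pass to a resolution. The positive part $P$ of the Zariski
decomposition of $Z$ satisfies $0\le P\le Z$. Hence $P^2=P\cdot Z\le0$.
\qed

\paragraph{The base curve.}
Let $k$ be the largest integer such that $|H-kL|$ is not empty. All members
of this system are prime. By lemma \ref{big} and proposition
\ref{nonvanishing}, $k$ is 0 or 1, and there are sections
$$
   s_1\in H^0(\EE(-k)),\qquad s_2\in H^0(\EE)
$$
that are independent over ${\mathbb C}(\PP^2)$. Indeed, $s_1$ generates a
saturated subsheaf $\OO(k)\subset\EE$, and $h^0(\EE)>h^0(\OO(k))$. If $k=0$,
we take $s_1$ general in the pencil $\langle s_1,s_2\rangle$. Put
$$
   \Lambda=\{s_1=s_2=0\}\subset\PP(\EE),\qquad
   D=Y\cap\{s_1=0\},\qquad C=Y\cap\Lambda.
$$
Then $C$ is a Cartier divisor of class $H|_D$ on the integral surface $D$. By
lemma \ref{big} it is big.

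Write $C=C^h+V$, where $V$ is made of the components contracted by $\pi$ and
$C^h$ of the others. We denote the irreducible components of $C^h$ by $C_i$.
By lemma \ref{notbig},
\begin{equation}
\label{impossible}
   \mbox{it is impossible that $V=0$ and $H\cdot C_i\le0$ for all $i$.}
\end{equation}

Exterior multiplication by $s_1\wedge s_2$ maps $\EE$ onto a sheaf
$I_W(9-d-k-j)$. Here $W\subset\PP^2$ is a finite scheme, and $j\ge0$ is the
degree of the divisorial part of the zero locus of $s_1\wedge s_2$. By
(\ref{form}), the image of $q$ under this map is a section
\begin{equation}
\label{beta}
   \beta\in H^0\bigl(I_W^2(12-d-2k-2j)\bigr).
\end{equation}
It is nonzero, since otherwise $\pi$ would have a rational section. So either
$k=j=0$, or else $k+j=1$ and $W$ is empty.

If $k=1$, then $d=9$ and $\Lambda$ is the plane defined by the quotient
$\EE\to\OO(-1)$. The curve $C$ is a line in this plane, and $H\cdot C=-1$.
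This contradicts (\ref{impossible}). From now on $k=0$.

\paragraph{The case $j=0$.}
The curve $B=\{\beta=0\}$ has degree at most 3. By (\ref{beta}), the ideal
$I_W$ is not contained in the square of any maximal ideal. In particular,
$s_1$ and $s_2$ have no common zero. Near a point $p\in W$ we can therefore
choose local coordinates $u,v$ and a basis $x,y,z$ of $\EE$ such that
\begin{equation}
\label{local0}
   I_W=(u,v^r),\qquad s_1=z,\qquad\Lambda=\{z=uy-v^rx=0\}.
\end{equation}
Locally $\beta=q(u,v^r,0)$.

Thus $\sigma:\Lambda\to\PP^2$ is the blow-up of $W$. If $E_W$ is its
exceptional Cartier divisor, then
$$
   H|_\Lambda=(9-d)L-E_W,\qquad C=\sigma^*B-2E_W.
$$
It follows that $H\cdot C_i\le0$ for all $i$. So $V\ne0$ by
(\ref{impossible}).

Write $V=\sum\nu_pl_p$, where $l_p=\sigma^{-1}(p)$ and the sum is over the
points $p\in W$ with $\nu_p>0$. At such a point all coefficients of
$q(x,y,0)$ vanish, so $B$ has a triple point there. Hence $d=9$, and $B$ is a
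sum of three lines through $p$, not necessarily distinct. Each $C_i$ maps
isomorphically onto one of these lines.

Let $r_1,r_2,r_3\le r$ be the lengths at $p$ of the intersections of the
three lines with $W$. By (\ref{local0}), these are also the orders of their
pullbacks along $l_p$, while $E_W$ has order $r$. Therefore
$$
   \nu_p=r_1+r_2+r_3-2r\le\min(r_1,r_2,r_3).
$$
The number $E_W\cdot C_i$ is the length of $W\cap\pi(C_i)$. Summing over $p$,
we get
\begin{equation}
\label{negative}
   H\cdot C_i\le-\sum_p\nu_p\qquad\mbox{for all }i.
\end{equation}

\paragraph{The case $j=1$.}
Here $d$ is 9 or 10, and there is an exact sequence of vector bundles
$$
   0\longrightarrow{\cal F}\longrightarrow\EE\longrightarrow\OO(8-d)
    \longrightarrow0
$$
with $c_1({\cal F})=1$. The sections $s_1,s_2$ belong to $\cal F$. The map
$\OO^2\to{\cal F}$ that they define degenerates along a line
$\ell_0=\{\lambda=0\}$. It has rank one at every point of $\ell_0$, because
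its determinant vanishes to first order. Its image in ${\cal F}|_{\ell_0}$ is
a subbundle $\OO_{\ell_0}(c)$, and its cokernel is $\OO_{\ell_0}(1-c)$. We
have $c\ge1$: otherwise some member of the pencil would vanish along
$\ell_0$, contrary to $k=0$.

In a suitable local basis,
\begin{equation}
\label{local1}
   s_1=z,\qquad\Lambda=\{z=\lambda y=0\}.
\end{equation}
So $\Lambda$ is the union of the plane $\Pi=\PP(\OO(8-d))$ and a ruled
surface $\FF$ over $\ell_0$. They meet along a section $\Xi$ of $\FF$, and on
$\FF$ we have
$$
   \Xi\sim H+(c-1)L,\qquad\Xi^2=c+7-d,\qquad\Xi\cdot(Y\cap\FF)=10-d.
$$

If $d=10$, then $\beta$ is a nonzero constant and $Y\cap\Pi$ is empty. The
curve $C$ lies on $\FF$ and is disjoint from $\Xi$. Hence $V=0$ and
$H\cdot C_i=(1-c)L\cdot C_i\le0$, which contradicts (\ref{impossible}). So
$d=9$.

Suppose $c=1$. Then $\cal F$ is an extension of $\OO_{\ell_0}$ by $\OO^2$, so
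it is generated by three sections. The kernel of $\OO^3\to{\cal F}$ is
$\OO(-1)$, and the Euler sequence gives ${\cal F}\simeq\QQ$. As
$H^1(T_{\PP^2})=0$, we obtain $\EE\simeq\QQ\oplus\OO(-1)$. In this case $Y$
is special.

Suppose $c\ge2$. The curve $\Gamma=Y\cap\Pi$ is a line with
$H\cdot\Gamma=-1$. The section $\Xi$ is nef on $\FF$ and has degree 1 on
$Y\cap\FF$. So a component $C_i\subset\FF$ satisfies
$$
   H\cdot C_i=\Xi\cdot C_i-(c-1)L\cdot C_i\le0.
$$
Again $V\ne0$ by (\ref{impossible}). Since $\Xi\cdot(Y\cap\FF)=1$, the curve
$V$ is a single fiber $l_p$ of $\FF$ with multiplicity $\nu_p=1$, and
$\Xi\cdot C_i=0$ for all $C_i\subset\FF$. An irreducible curve on a
Hirzebruch surface that is orthogonal to a nef section is itself a section.
The line $\Gamma$ passes through the point $l_p\cap\Pi$. Thus every $C_i$
maps isomorphically onto a line through $p$, and (\ref{negative}) holds in
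this case too.

\paragraph{Vertical components.}
If $Y$ is not special, both cases lead to the same situation. We have $d=9$
and $V=\sum\nu_pl_p\ne0$, where $l_p$ is the fiber of $\Lambda$ over $p$.
Every $C_i$ maps isomorphically onto a line that contains all these points
$p$, and (\ref{negative}) holds.

We claim that $D$ is smooth at each point of $C^h\cap V$. These are finitely
many base points of the pencil, so for each of them it is enough to find one
member that is smooth there. If $\Lambda$ is smooth at the point, then $ds_1$
and $ds_2$ are independent on $\PP(\EE)$. They cannot both vanish on the
tangent space of the smooth hypersurface $Y$, and the claim follows.

Otherwise, by (\ref{local0}) and (\ref{local1}), the point is $y=z=0$ in the
fiber over $p$, and either $j=1$, or $j=0$ and $r\ge2$. Write
$$
   q(x,y,0)=q_0x^2+q_1xy+q_2y^2,\qquad q_0,q_1,q_2\in\mm_p.
$$
If $j=1$, then $q_0$ is the nonzero linear form $\beta$. If $j=0$, then
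$\beta=q_0u^2+q_1uv^r+q_2v^{2r}$ has multiplicity 3 at $p$. In both cases
$q_0\notin\mm_p^2$. Hence the surface $D=\{z=q=0\}$ is smooth at our point.

Consequently $C^h$ and $V$ are Cartier divisors on $D$. Each $C_i$ meets each
$l_p$ in one reduced point. Since $L\cdot C^h=H^2\cdot L=3$, we get
$$
   V\cdot C_i=\sum_p\nu_p,\qquad C^h\cdot l_p=3,\qquad
   V\cdot l_p=H\cdot l_p-3=-2.
$$
Put $Z=C+V$. Then $Z\cdot l_p=-1$, and $Z\cdot C_i\le0$ by (\ref{negative}).
By lemma \ref{notbig}, $Z$ is not big. But $Z\ge C$ and $C$ is big. This
contradiction proves proposition \ref{special}.
\qed

\paragraph{Proof of theorems \ref{general} and \ref{main}.}
Let $X$ be as in theorem \ref{general}. Suppose a conic bundle $Y$ is square
birational to $X$, and that a non-square link starts from $Y$. We have
$\gamma(Y)=\gamma(X)\ge8$. By propositions \ref{reduction} and \ref{model},
$Y$ satisfies {\bf(L)}. By proposition \ref{special} it is special.

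Since $H-\eps L$ is movable, proposition \ref{tau} shows that $\tau^*L\ne L$.
The involution $\tau^*$ preserves the two-dimensional movable cone of $Y$,
and $L$ spans one of its edges. So $\tau^*L$ spans the other edge, and the
contraction defined by this edge is $\pi\circ\tau$. Hence the link ends with
a Mori fiber space isomorphic to $Y\to\PP^2$.

Now factor a birational map from $X$ to a Mori fiber space into links. By
induction, every Mori fiber space in the chain is square birational to $X$.
If $X$ is not square birational to a special conic bundle, then every link in
the chain is square. This proves theorem \ref{general}.

Let $X$ be as in theorem \ref{main}. By lemma \ref{plane}, $\gamma(X)\ge8$,
and a plane model of the base whose ramification curve has degree at most 11
differs from the given one by a projective transformation. That curve is
therefore nodal of degree $d$. So theorem \ref{general} applies, and a
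special model can occur only if $d=9$.
\qed

\section{Proof of corollary \ref{cor}}

{\it(i)} This follows from rigidity, because square maps preserve the
dimension of the base.

\noindent{\it(ii)} Suppose $X'$ is birational to $X$, and let $d'$ be the
degree of its discriminant. By theorem \ref{main} there is a square map
between them. It covers a Cremona map of some degree $n$. Lemma \ref{plane}
gives $d'-3\ge n(d-3)$. In particular $d'\ge9$, so by symmetry
$d-3\ge n(d'-3)$. Hence $n=1$. This projective transformation identifies the
two Brauer classes, and therefore their residues.

Conversely, a Brauer class over ${\mathbb C}(\PP^2)$ is determined by its
residues \cite{AM}, and a conic is determined by its Brauer class.

\noindent{\it(iii)} We first check that a general curve of degree 9 is not
the discriminant of a special conic bundle. For $\EE=\QQ\oplus\OO(-1)$ the
forms $q$ fill a space of dimension $42+15+3=60$. The 8-dimensional additive
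group ${\rm Hom}(\OO(-1),\QQ)$ acts on this space and preserves $\det q$. It
acts freely on the forms with $q|_\Pi\ne0$. So the determinants of special
conic bundles form a set of dimension at most 52 in the 55-dimensional space
of forms of degree 9.

By (ii) and theorem \ref{main}, $X$ is therefore superrigid. Every
birational automorphism of $X$ covers a Cremona map, and this map lies in $G$
by the proof of (ii). Each element of $G$ preserves the Brauer class, so it
lifts to a birational automorphism of $X$. The kernel of $\Bir(X)\to G$ is
$\Aut(X_\eta)$. Finally, $G$ is finite, because a nodal plane curve of degree
at least 4 has a finite group of projective automorphisms.
\qed

\end{document}
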